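# Klingen Eisenstein series and an Euler system for triple products

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f_1,f_2,f_3$ be newforms of the same even weight $k\geq 8$ and let $\psi$ be a Dirichlet character. At suitable ordinary primes we construct a tame Euler system for the eight-dimensional Galois representation of $f_1\times f_2\times f_3\times\psi$. The classes are restrictions of Klingen Eisenstein classes to Humbert surfaces. A reciprocity law relates the bottom class to $L(f_1\times f_2\times f_3\times\psi,2k-2)$ and shows that it is non-zero. Under a condition on $\psi$ we deduce that the Bloch–Kato Selmer groups at this non-central critical point vanish.

## 1. Introduction

Eisenstein series enter the study of Selmer groups in two ways. A congruence with a cusp form produces Selmer classes. The cohomology class of an Eisenstein series can instead be used to build an Euler system, which bounds Selmer groups from above. Kato [Kat] carried out the second programme for one modular form, and Kings, Loeffler and Zerbes [KLZ] completed it for a product of two.

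For a product of three forms the available classes come from diagonal cycles; see for example [DR], [BSV] and [Li]. These exist only at the self-dual central twist. To our knowledge neither an Euler system over cyclotomic fields nor a vanishing theorem at a non-central critical point has been obtained for a general triple product.

In this paper we obtain both from the Klingen Eisenstein series on $\mathrm{GSp}_4$. Let $f_1,f_2,f_3$ be newforms of even weight $k\geq 8$, trivial character and arbitrary levels, with $p$-adic representations $V_1,V_2,V_3$. Put
$$V=V_1\otimes V_2\otimes V_3\otimes\psi(2k-2).$$
Then $L(V,0)$ is the rightmost critical value of the triple product $L$-function. It is non-zero, so the Bloch–Kato conjecture predicts that
$$H^1_f(\mathbf Q,V)=H^1_f(\mathbf Q,V^*(1))=0.\tag{1.1}$$
We work at a prime $p>4k$ which is ordinary, is not anomalous, and has large Galois image (Assumption 2.1).

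Berger, Brown and Klosin [BBK] showed that, under certain conditions, primes dividing the normalized value $L(2k-2,\mathrm{Sym}^2f_3)$ give congruences between the Klingen series of $f_3$ and cusp forms. Such congruences obstruct the integrality of the Eisenstein class. Our first main result is that this $L$-value clears the denominators of the class, uniformly in twists and with group ring coefficients (Theorem 4.2).

We then restrict these classes to Humbert surfaces of discriminant $p^{2r}$ and let $r$ grow. This gives our second main result: an Euler system for $V$ (Theorem 5.3) whose bottom class has non-zero dual exponential (Theorem 6.1).

Our third main result is that (1.1) holds whenever $\psi$ takes a value in $\mathbf Z_p^\times\setminus\{\pm1\}$ (Theorem 7.1). It involves no hypothesis on Fourier coefficients, regulators or auxiliary Selmer groups.

We treat equal weights and the extreme critical points only. The Euler system is tame, in that we do not construct classes along the cyclotomic $\mathbf Z_p$-extension. We also do not compute the constant in the reciprocity law, so we do not bound the order of the Selmer group by the $L$-value.

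The strategy of restricting an Eisenstein class, and of deducing its integrality from Fourier coefficients, is due to Sangiovanni Vincentelli and Skinner [SS]. They applied it to Siegel Eisenstein series and the adjoint of one form; see also [BuS]. Our embeddings at $p$ are those of Böcherer and Schmidt [BS]. The use of local multiplicity one to prove norm relations comes from [LSZ], and the computation at the cusp is modelled on [Kat].

## 2. Background and notation

Fix an even integer $k\geq8$ and put $j=k-2$. Fix $N>1$, a Dirichlet character $\psi$ modulo $N$, and newforms $f_i\in S_k(\Gamma_0(N_i))$ with $N_i\mid N$ for $i=1,2,3$. Let $\pi_i$ be the unitary automorphic representation of $f_i$.

Fix a prime $p\nmid N$ and an isomorphism $\mathbf C\cong\overline{\mathbf Q}_p$. Let $E/\mathbf Q_p$ be a sufficiently large finite extension, with integers $\mathcal O$ and uniformizer $\lambda$. The cyclotomic character $\epsilon$ has Hodge–Tate weight $+1$. We write $\mathrm{Fr}_\ell$ for a geometric Frobenius. A Dirichlet character $\chi$ is viewed as a Galois character and as an idele class character by $\chi(\mathrm{Fr}_\ell)=\chi_\ell(\ell)=\chi(\ell)$.

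Let $V_i$ be the representation with $\operatorname{tr}(\mathrm{Fr}_\ell)=a_\ell(f_i)$, and let $T_i$ be a stable lattice. Let $T\subset V$ be the resulting lattice. The representation $V$ is pure of weight $1-k$. Its Hodge–Tate weights are $2k-2,\ k-1,\ 0,\ 1-k$, with multiplicities $1,3,3,1$.

**Assumption 2.1.** Throughout the paper we assume the following.

1. $p>4k$, and each $f_i$ is ordinary at $p$, with unit root $\alpha_i$.
2. In suitable bases the image of $G_{\mathbf Q(\mu_{p^\infty})}$ in $\prod_i \mathrm{GL}(T_i)$ is $\prod_i\mathrm{SL}_2(\mathcal O_i)$, where each $\mathcal O_i$ is the ring of integers of a subextension of $E/\mathbf Q_p$.
3. $\psi(p)\alpha_i^2\not\equiv\alpha_1\alpha_2\alpha_3\pmod\lambda$ for $i=1,2,3$.

Condition (2) holds for almost all $p$ if no $f_i$ has complex multiplication or inner twists, and none is a twist of a conjugate of another [Lo]. The group in (2) is perfect, so it is also the image of $G_{\mathbf Q^{\rm ab}}$. In particular $T/\lambda$ is absolutely irreducible.

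Let $T_i^+\subset T_i$ be the unramified $G_{\mathbf Q_p}$-stable line. Omitting the twist from the notation, let $T^+\subset T$ be the sum of the tensor products having $T_i^+$ in two of the three positions. Put
$$T^\sharp=T^++T_1\otimes T_2\otimes T_3^+ .$$
These have ranks $4$ and $5$. The quotient $T/T^+$ has three unramified constituents, and one on which inertia acts by $\epsilon^{1-k}$. By (1) and (3), all four are non-trivial modulo $\lambda$.

Let $e_1,e_1',e_2,e_2'$ be a symplectic basis of $\mathbf Q^2\oplus\mathbf Q^2$. Put
$$G=\mathrm{GSp}_4\supset H=\mathrm{GL}_2\times_{\det}\mathrm{GL}_2 .$$
Modulo scalars this is the pair $\mathrm{SO}_5\supset \mathrm{SO}_4$. Let $K_H\subset H(\widehat{\mathbf Z})$ have level $\Gamma_0(N)$ in both factors.

We write $X_K$ for the Siegel moduli stack over $\mathbf Q$ of level $K$. A bar denotes base change to $\overline{\mathbf Q}$. For the universal abelian surface $\mathcal A$, let $\mathbb L\subset(\wedge^2T_p\mathcal A)(-1)$ be the primitive part, which is self-dual. Let $\mathbb V$ be the harmonic summand of $\mathrm{Sym}^{k-3}\mathbb L$. It is pure of weight $0$. Let $M_k(K)$ be the space of Siegel modular forms of weight $k$.

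**Theorem 2.2.** *Let $K$ be neat. In (a)–(c) suppose that $K_p=G(\mathbf Z_p)$.*

*(a)* [FC, VI.5–6], [F2] *The group $H^i(\overline X_K,\mathbb V)[1/p]$ is crystalline, and its Hodge filtration jumps only in degrees $3-k,1,2,k$. For $i=3$ one has $\mathrm{Fil}^k=M_k(K)$, compatibly with Hecke operators.*

*(b)* [FC, VII.4] *Let $\ell$ be a good prime. On a Hecke eigenspace with trivial central character and Satake parameter $s\in\mathrm{Sp}_4$, the element $\mathrm{Fr}_\ell$ is annihilated by $\det(X-\ell^{3/2}s)$.*

*(c)* [F2], [MT], [LS] *For principal $K$, the Fontaine–Laffaille module of $H^3(\overline X_K,\mathbb V)/{\rm torsion}$ is the integral logarithmic de Rham cohomology modulo torsion. In particular it contains the classes of $p$-integral modular forms.*

*(d)* [HL], [YZ] *Let $K$ be hyperspecial at an odd prime $\ell_0\neq p$ with $\ell_0^4\not\equiv1\pmod p$. Let $\mathfrak m$ be a maximal ideal of the mod $p$ Hecke algebra at $\ell_0$. Suppose that no root takes a value in $\{1,\ell_0^{\pm1}\}$ on its Satake parameter. Then $H^i(\overline X_K,\overline{\mathbf F}_p)_{\mathfrak m}=0$ for $i<3$.*

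For squarefree $m$ prime to $Np$, let $\mathbf Q(m)$ be the maximal $p$-subextension of $\mathbf Q(\mu_m)$, with group $\Delta_m$. For a Galois module $S$ put $S\langle m\rangle=S\otimes\mathcal O[\Delta_m]$, where $\mathrm{Fr}_\ell$ acts on the second factor by the class of $\ell$. Thus $H^1(\mathbf Q,S\langle m\rangle)=H^1(\mathbf Q(m),S)$. Put $R_m=\overline{\mathbf Z}_p[\Delta_m]$. The letter $\chi$ will denote $\psi\eta$, with $\eta$ a character of some $\Delta_m$.

## 3. Klingen Eisenstein series

### 3.1. Definitions

Let $P\subset G$ be the stabilizer of the line through $e=e_1+e_2$. For $u\in P$ let $t(u)$ be its eigenvalue on $e$. Let $A(u)$ be its matrix on $e^\perp/e$ in the basis $e_1,\ e_1'-e_2'$. Let $\Pi_\chi$ be the space of smooth functions $\Phi:G(\mathbf A_f)\to\pi_{3,f}$ satisfying
$$\Phi(ug)=\big(\chi|\cdot|^{k/2}\big)\big(t(u)^2/\det A(u)\big)\,\pi_3(A(u))\Phi(g).$$
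We adjoin the holomorphic vector at infinity and sum over $P(\mathbf Q)\backslash G(\mathbf Q)$. This gives an absolutely convergent Klingen series $\mathcal E(\Phi)$ of weight $k$.

The central character of $\Pi_\chi$ is trivial. At an unramified prime $\ell$ its Satake parameter is
$$\{xy,\ x^{-1}y,\ xy^{-1},\ x^{-1}y^{-1}\},\qquad y=\chi(\ell)\ell^{-j/2},\tag{3.1}$$
where $x^{\pm1}$ are the parameters of $\pi_{3,\ell}$. Since $|x|=1$ and $j>1$, no root takes the value $\ell$. Hence $\Pi_{\chi,\ell}$ is irreducible.

The period of $\mathcal E(\Phi)$ against $\pi_1\otimes\pi_2$ unfolds to a product of local integrals
$$Z_v(\Phi,W_1,W_2)=\int W_\Phi(h)W_1(h_1)W_2(h_2)\,dh.$$
The integral is over $H(\mathbf Q_v)$ modulo scalars and the upper unipotent subgroup. Here $W_\Phi(h)$ is the Whittaker functional of $\pi_{3,v}$ applied to $\Phi(h)$, and $W_1,W_2$ are Whittaker functions for the opposite additive character. For spherical vectors, and for any tempered unramified $\sigma=\sigma_1\otimes\sigma_2$ trivial on the scalars of $H$, one has
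$$Z_\ell=\frac{L_\ell\big(\frac{k-1}2,\sigma\times\pi_3\times\chi\big)}{L_\ell(2k-2,\mathrm{Sym}^2f_3\otimes\chi^2)}.\tag{3.2}$$
This is the integral for $\mathrm{SO}_4\times\mathrm{GL}_2$ of [GPR, Part B]; compare [G2].

For $v\mid Nm$ let $\xi_v\in\pi_{3,v}$ have Kirillov function $\chi_v^{-1}1_{\mathbf Z_v^\times}$. Let $\Phi_v$ be the section supported on $P(\mathbf Q_v)K_{H,v}$ with value $\xi_v$ on $K_{H,v}$.

This is well defined. Indeed, $P\cap H$ consists of the pairs $(n(a_1)d,n(a_2)d)$ with $d=\operatorname{diag}(t,t')$. Such a pair acts through $(\chi|\cdot|^{k/2})(t/t')\,\pi_3(n(a_1+a_2)d)$, which fixes $\xi_v$ when the pair lies in $H(\mathbf Z_v)$. The support is open because $PH$ is open.

For normalized new vectors $W_1,W_2$ only $\mathbf Z_v^\times$ contributes to the torus integral. Hence
$$Z_v(\Phi_v,W_1,W_2)\neq0,\qquad\text{and}\qquad Z_v(\Phi_v,W_1,W_2)=1\ \text{ if }v\mid m.\tag{3.3}$$
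Let $\Phi_{m,\chi}$ have these components at $v\mid Nm$ and be spherical elsewhere. Let $K_m\subset G(\widehat{\mathbf Z})$ be the common stabilizer of the $\Phi_{m,\chi}$. It contains $K_H$, so $X_{K_m}$ is geometrically connected.

### 3.2. Integrality

**Proposition 3.1.** *There is $\Omega\in\mathbf C^\times$ with the following property. For every $m$ there is a form $\mathcal E_m$ of level $K_m$, with Fourier coefficients in $R_m$, whose specialization at each $\eta$ is*
$$\Omega^{-1}L^{Nm}(2k-2,\mathrm{Sym}^2f_3\otimes\chi^2)\,\mathcal E(\Phi_{m,\chi}).$$

*Proof.* Consider sections $F=\otimes F_v$ of the representation of $\mathrm{Sp}_6(\mathbf A)$ induced, without normalization, from the character $\chi^2|\cdot|^k\circ\det$ of the Siegel parabolic. We take $F_\infty$ holomorphic of weight $k$, and $F_v$ spherical for $v\nmid Nm$. For $v\mid Nm$ we take $F_v$ to have values in $R_m$, with $\eta$ the tautological character. Let $\mathcal G(F)$ be the associated Eisenstein series multiplied by $L^{Nm}(k,\chi^2)L^{Nm}(2k-2,\chi^4)$.

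We claim that $\mathcal G(F)$ has coefficients in $c_\infty R_m$, where $c_\infty\neq0$ depends only on $k$. Choose $v_0\mid N$. By a partition of unity, $F_{v_0}$ is a sum of translates of $R_m$-valued sections supported on the big cell. Translation at $v_0$ preserves $p$-integral forms, by the $q$-expansion principle [FC, V.1]. So we may assume that $F_{v_0}$ is supported on the big cell.

The Fourier coefficient of index $B$ is then a product of local Whittaker integrals. The archimedean one vanishes unless $B>0$, when it contributes $c_\infty\det(B)^{k-2}$. For $v\mid Nm$ the integral stabilizes on a compact subgroup [Kar]. It is thus a finite sum of values of $F_v$ with coefficients in $\mathbf Z[1/v,\mu_{v^\infty}]$, and lies in $R_m$.

For $v\nmid Nm$ the normalized integral is $P_v(\chi^2(v)v^{-k})$, where $P_v\in\mathbf Z[X]$ is the polynomial part of the Siegel series. This is integral if $v\neq p$. For $v=p$ put $d=\operatorname{ord}_p\det B$. The functional equation [Ka] gives
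$$p^{(k-2)d}P_p(\chi^2(p)p^{-k})=\pm\chi(p)^{2d}P_p(\chi^{-2}(p)p^{k-4}),$$
which is integral. This proves the claim.

Let $\phi\in\pi_3$ be the holomorphic vector with components $\xi_v$ for $v\mid N$ and spherical components elsewhere. It is independent of $m$ and $\eta$. Restrict $\mathcal G(F)$ to $\mathrm{Sp}_4\times\mathrm{SL}_2$ and pair with $\phi$. By the pullback formula [G1], [Bö], [Sh] the result is a Klingen series. Up to the normalizing factors, its local sections are
$$g\longmapsto\int_{\mathrm{SL}_2(\mathbf Q_v)}F_v(\delta\cdot(g,g'))\,\pi_3(g')\phi_v\,dg',\tag{3.4}$$
where $\delta$ represents the open orbit. The archimedean place contributes a non-zero constant. The normalized unramified places contribute $L^{Nm}(2k-2,\mathrm{Sym}^2f_3\otimes\chi^2)$.

For $v\mid m$ put $K_v'=\mathrm{SL}_2(\mathbf Z_v)$. For $v\mid N$ fix a compact open $K_v'$ stabilizing $\xi_v$. Give these groups volume one. The $K'_v$-invariant sections $F_v$ supported on the open orbit form the representation induced from $\chi^2|\cdot|^k\otimes C_c(\mathrm{SL}_2(\mathbf Q_v)/K_v',R_m)$ on the Klingen parabolic.

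Parabolic induction is exact. So the image of (3.4) contains every section with values in the $R_m[\mathrm{SL}_2(\mathbf Q_v)]$-span of $\phi_v$. The restriction of $\Phi_v$ to $\mathrm{Sp}_4$ is such a section. For $v\mid m$ this follows from finite Fourier inversion, which writes $\xi_v$ as an $R_m$-combination of the vectors $n(a/v)\phi_v$.

We can therefore choose $F$ so that the pullback is a fixed multiple of the required series. Its Fourier coefficients are obtained by applying one fixed linear functional to elliptic modular forms with coefficients in $c_\infty R_m$. The level of these forms is independent of $m$, so the functional has bounded denominator. We absorb the constants into $\Omega$. ∎

### 3.3. Non-vanishing of a period

Let $U$ be the operator $a(B)\mapsto a(pB)$ on Siegel forms. By (3.1) it has exactly one unit eigenvalue on the Siegel parahoric invariants of $\Pi_{\psi,p}$, namely $\gamma=\psi(p)\alpha_3$. The spherical vector generates the Jacquet module, so its $\gamma$-component $\Phi_\gamma$ is non-zero. Let $\mathcal E^{\rm ord}$ be the corresponding component of $\mathcal E_1$.

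For $i=1,2$ let $\Lambda_i$ be the following functional on $M_k(\Gamma_0(Np))$: take the trace to level $N_ip$, and then the coefficient of the ordinary stabilization of $f_i$. Put $\Lambda=\Lambda_1\otimes\Lambda_2$. Write $D$ for restriction of a Siegel form to diagonal matrices.

**Proposition 3.2.** *The number $\Lambda(D\mathcal E^{\rm ord})$ is the product of $L^{Np}(f_1\times f_2\times f_3\times\psi,2k-2)$ and finitely many non-zero factors. In particular it is non-zero.*

*Proof.* The functional $\Lambda_i$ is the Petersson pairing with a vector of $\pi_i$ which is new away from $p$. Its component $w_i$ at $p$ is an eigenvector of the transpose of $U_p$. Unfold the period and use (3.2) and (3.3). The Euler product converges absolutely. The archimedean integral is a non-zero multiple of $\iint(y_1y_2)^{k-2}e^{-4\pi(y_1+y_2)}dy_1dy_2$. It remains to show that $Z_p(\Phi_\gamma,w_1,w_2)\neq0$. By (3.2) the functional $Z_p$ is not identically zero.

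Since $\Pi_{\psi,p}$ is irreducible, we may realize it on the Lagrangian Grassmannian $\mathrm{LG}$. It is induced from an irreducible unramified principal series $\sigma$ of the Siegel Levi. We choose $\sigma$ so that $\Phi_\gamma$ is supported on the Lagrangians
$$\langle e_1'+z_{11}e_1+z_{12}e_2,\ e_2'+z_{12}e_1+z_{22}e_2\rangle,\qquad z_{ab}\in\mathbf Z_p,$$
where its value is the spherical vector of $\sigma$. Likewise we realize $\pi_{i,p}$ on $\mathbf P^1$ so that $w_i$ is supported on the lines congruent to $\langle e_i\rangle$ modulo $p$. Then $Z_p$ is an $H$-invariant distribution on the five-dimensional space $\mathrm{LG}\times\mathbf P^1\times\mathbf P^1$.

A point $(L,l_1,l_2)$ is outside the open orbit in two cases:

- $L$ is a sum of two lines, one in each plane;
- $L$ is the graph of a map taking $l_1$ to $l_2$.

In both cases the stabilizer contains a conjugate $h$ of $(\operatorname{diag}(p,1),\operatorname{diag}(p,1))$. In the first case we take $h$ scalar on $L$, so that it acts on $\sigma$ by a scalar. In the second, an equivariant functional on the fibre factors through the Jacquet module of $\sigma$.

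In normalized terms, $h$ acts in either case by parameters (3.1), of absolute value $p^{\pm j/2}$. The characters inducing $\pi_{1,p}$ and $\pi_{2,p}$ are unitary. The modulus characters contribute at most five factors $p^{\pm1/2}$. Since $j\geq6$, these orbits carry no invariant distribution.

Thus $Z_p$ is non-zero on the open orbit. There the stabilizer acts on $L$ as a split maximal torus, and $Z_p$ is the integral of a non-zero unramified torus functional on $\sigma$. Such a functional is a multiple of the normalized Hecke integral, so it does not kill the spherical vector.

The part of the support of $\Phi_\gamma\otimes w_1\otimes w_2$ where $z_{12}\in\mathbf Z_p^\times$ is a single orbit of the Iwahori subgroup of $H$, and it lies in the open orbit. Its contribution is therefore non-zero. The part of $\Phi_\gamma$ where $p\mid z_{12}$ is a multiple of $(U_p\otimes U_p)\Phi_\gamma$, so its contribution is a multiple of $Z_p(\Phi_\gamma,w_1,w_2)$. Subtracting, the first contribution is also a multiple of $Z_p(\Phi_\gamma,w_1,w_2)$, which is therefore non-zero. ∎

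## 4. Eisenstein classes and Fontaine–Laffaille modules

We first choose an auxiliary prime $\ell_0\equiv1\pmod{2N}$ which is a primitive root modulo $p$. In (3.1) the roots take the values $x^{\pm2}$, $y^{\pm2}$ and $x^{\pm2}y^{\pm2}$. As $p>4k$, the value $y^2=\ell_0^{-j}$ avoids $\{1,\ell_0^{\pm1}\}$ modulo $p$.

The remaining conditions of Theorem 2.2(d) exclude at most ten values of $a_{\ell_0}(f_3)$ modulo $\lambda$. The trace takes at least $p$ values on any coset of $\mathrm{SL}_2(\mathbf F_p)$. By Assumption 2.1(2) and Chebotarev we may therefore choose $\ell_0$ so that Theorem 2.2(d) applies to the maximal ideal $\mathfrak m$ of $\Pi_\psi$. Every $\Pi_{\psi\eta}$ has the same maximal ideal. From now on $m$ is prime to $\ell_0$.

By the Hochschild–Serre spectral sequence, at every level which is hyperspecial at $\ell_0$ we have
$$H^i(\overline X_K,\mathbb V)_{\mathfrak m}=0\quad(i<3),\qquad H^3(\overline X_K,\mathbb V)_{\mathfrak m}\text{ is torsion-free}.\tag{4.1}$$
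Moreover $H^3(\overline X_K,\mathbb V)_{\mathfrak m}$ is the module of $K$-invariants in the cohomology at any normal subgroup of this kind.

Put $S=T_3\otimes\psi(k)$. Let $S_m^\vee$ be the $\mathcal O[\Delta_m]$-dual of $S\langle m\rangle$. Its specialization at $\eta$ is $W_\chi=V_3\otimes\chi^{-1}(-1)$. The step $\mathrm{Fil}^k$ of its Fontaine–Laffaille module is free of rank one over $\mathcal O[\Delta_m]$. By compactness we can choose generators $\omega_m$ which are compatible as $m$ varies. Let $\omega_\chi$ be their specializations.

**Lemma 4.1.** *There is a unique $G(\mathbf A_f^p)\times G_{\mathbf Q}$-equivariant map*
$$\mathrm{Eis}_\chi:\Pi_\chi^{G(\mathbf Z_p)}\otimes W_\chi\longrightarrow\varinjlim_{K^p}H^3(\overline X_K,\mathbb V)\otimes\overline{\mathbf Q}_p$$
*whose de Rham realization sends $\Phi\otimes\omega_\chi$ to $\mathcal E(\Phi)$.*

*Proof.* Let $W$ be the finite-dimensional space of equivariant maps from $\Pi_\chi^{G(\mathbf Z_p)}$ to the target. By Theorem 2.2(b) and (3.1), $\mathrm{Fr}_\ell$ on $W$ is annihilated by a product of two quadratic polynomials. The roots of the first have weight $3-j$. The second is the characteristic polynomial of $\mathrm{Fr}_\ell$ on $W_\chi$.

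The weights of $H^3(\overline X_K,\mathbb V)$ are at least $3$, so the second factor alone annihilates $W$. By Chebotarev and [BLR], $W$ is a direct sum of copies of $W_\chi$. Hence
$$\mathrm{Fil}^kD_{\rm dR}(W)=\omega_\chi\otimes\operatorname{Hom}_{G_{\mathbf Q}}(W_\chi,W).$$
By Theorem 2.2(a) the map $\mathcal E$ is an element of this space. ∎

By (4.1), the $\mathfrak m$-part of the continuous étale cohomology of $X_K$ over $\mathbf Q$ in degree three is the module of Galois invariants in geometric cohomology. So $\mathrm{Eis}_\chi(\Phi)$ defines a canonical class in $H^3(X_K,\mathbb V\otimes W_\chi^*)_{\mathfrak m}$.

**Theorem 4.2.** *For every $m$ there is a class*
$$x_m\in H^3(X_{K_m},\mathbb V\otimes S\langle m\rangle)_{\mathfrak m}\otimes_{\mathcal O}\overline{\mathbf Z}_p$$
*whose specializations are $\Omega^{-1}L^{Nm}(2k-2,\mathrm{Sym}^2f_3\otimes\chi^2)\,\mathrm{Eis}_\chi(\Phi_{m,\chi})$.*

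*Proof.* Fix $m$. Replace $\mathcal O$ by a finite extension over which all the data are defined, and put $R=\mathcal O[\Delta_m]$. The prescribed specializations give an $R[G_{\mathbf Q}]$-linear map
$$S_m^\vee\to\mathcal M[1/p],\qquad \mathcal M=H^3(\overline X_{K_m},\mathbb V)_{\mathfrak m}\otimes R.$$
We must show that it takes values in $\mathcal M$. By the remark following (4.1) we may pass to a principal level.

Let $I$ be the image in $\mathcal M[1/p]/\mathcal M$. Morphisms of Fontaine–Laffaille modules are strict, so $\mathrm{Fil}^k$ of the module attached to $I$ is generated by the image of $\omega_m$. This image is the class of $\mathcal E_m$. It is zero by Proposition 3.1 and Theorem 2.2(c).

On the other hand, every Jordan–Hölder factor of the $G_{\mathbf Q}$-module $I$ is $(T_3/\lambda)\otimes\psi^{-1}(-1)$, for which $\mathrm{Fil}^k\neq0$. Hence $I=0$. ∎

We enlarge $E$ so that $x_1$ has coefficients in $\mathcal O$.

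## 5. The Euler system

### 5.1. Humbert surfaces

For $r\geq1$ put $Y_r=Y_0(Np^{2r})$. Let $L$ be the $p^r$-torsion of the universal cyclic subgroup, and let $L_1,L_2$ be its pullbacks to $Y_r^2$. Let $Z_r\to Y_r^2$ classify generators $\theta$ of $L_1\otimes L_2(-1)$. This is the Shimura stack for $H$ whose level at $p$ is given, in terms of the usual matrix entries, by
$$c_1\equiv c_2\equiv0\pmod{p^{2r}},\qquad a_1\equiv d_2\pmod{p^r}.$$

Let $u_r\in G(\mathbf Q_p)$ be the upper unipotent element with $z_{11}=z_{22}=0$ and $z_{12}=p^{-r}$. For $h$ in this level group, multiplying out the blocks shows that $u_r^{-1}hu_r\in G(\mathbf Z_p)$. Right translation by $u_r$ therefore gives a morphism $\iota_r:Z_r\to X_{K_m}$.

The vector $w=e_1\wedge e_1'-e_2\wedge e_2'$ of the five-dimensional representation is fixed by $H$, and
$$p^ru_r^{-1}w=p^rw-2\,e_1\wedge e_2.\tag{5.1}$$
So $p^rw$ defines an integral section $w_r$ of $\iota_r^*\mathbb L$.

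Let $\mathbb M$ be the $j$-th symmetric power of the relative $H^1$ of the universal elliptic curve, with coefficients in $\mathcal O$. Let $e_{\rm ord}$ be the ordinary projector. Restriction to $L$ gives a map $\mathbb M/p^r\to L^{-j}$. By Hida theory [Hi] it induces an isomorphism
$$e_{\rm ord}H^1(\overline Y_0(Np),\mathbb M)/p^r\ \cong\ e_{\rm ord}H^1(\overline Y_r,L^{-j}).\tag{5.2}$$
The recipe defining $\Lambda_i$ gives a surjection from $e_{\rm ord}H^1(\overline Y_0(Np),\mathbb M)$ onto a lattice in $V_i$, which we identify with $T_i$.

Now multiply by $\theta^{-j}$, take the trace to $Y_r^2$, and apply $e_{\rm ord}$, (5.2) and these surjections. We obtain a Galois-equivariant map
$$\mathrm{tw}_r:H^2(\overline Z_r,\mathcal O)\longrightarrow (T_1\otimes T_2)(j)/p^r .$$
Since $\theta$ is part of the level structure at $p$, the spherical Hecke algebras of $H$ away from $Np$ act on the image through $\pi_1\otimes\pi_2$.

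**Lemma 5.1.** *The map $\mathrm{tw}_r$ factors through a Galois and Hecke stable direct summand $\mathcal H_r$ with the following properties.*

1. *It is torsion-free and cuspidal. Every Jordan–Hölder factor of $\mathcal H_r/\lambda$ is $(T_1\otimes T_2)(j)/\lambda$.*
2. *It has a saturated $G_{\mathbf Q_p}$-submodule $\mathcal H_r^+$ which maps into $(T_1^+\otimes T_2^+)(j)/p^r$. The constituents of the quotient are potentially unramified twists of $\epsilon^{-1}$ and $\epsilon^{-2}$. Modulo $\lambda$ they are constituents of $(T_1\otimes T_2/T_1^+\otimes T_2^+)(j)$.*

*Proof.* Let $Y_{1,r}$ and $Y_{2,r}$ be the covers of $Y_r$ classifying isomorphisms $L\cong\mu_{p^r}$ and $L\cong\mathbf Z/p^r$ respectively. Then $Z_r=(Y_{1,r}\times Y_{2,r})/(\mathbf Z/p^r)^\times$.

Localize the ordinary cohomology of $\overline Y_{i,r}$ at the maximal ideal of the Hida family of $f_i$. This ideal is not Eisenstein, so the result is a torsion-free cuspidal module $H_i$ concentrated in degree one. Its residual constituents are $T_1(j)/\lambda$ for $i=1$ and $T_2/\lambda$ for $i=2$. The corresponding summand for $Z_r$ is
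$$\mathcal H_r=(H_1\otimes H_2)^{(\mathbf Z/p^r)^\times}.$$
This gives (1). For (2), intersect with $H_1^+\otimes H_2^+$, where $H_i^+$ is given by the ordinary filtration [Wi]. The map $\mathrm{tw}_r$ respects the filtrations because the residual inertial characters of the submodule and the quotient are distinct. ∎

### 5.2. Norm relations

We have $\langle\iota_r^*x_m,w_r^{k-3}\rangle\in H^3(Z_r,S\langle m\rangle)\otimes\overline{\mathbf Z}_p$. The coarse space of $Z_r$ is an affine surface, and its stabilizers have order prime to $p$. So $H^3(\overline Z_r,\mathcal O)=0$, and the Hochschild–Serre spectral sequence gives a class
$$y_{m,r}\in H^1(\mathbf Q,\mathcal H_r\otimes S\langle m\rangle)\otimes\overline{\mathbf Z}_p .$$
For $\ell\nmid Np\ell_0m$ let $\mathcal P_\ell$ be the spherical Hecke operator for $H$, with coefficients in $\mathcal O[\Delta_m]$, whose Satake transform is $L_\ell(\frac{k-1}2,\sigma\times\pi_3\times\chi)^{-1}$.

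**Proposition 5.2.**

1. *The class $y_{m,r}$ is unramified outside $Npm$.*
2. *The projection $\Delta_{m\ell}\to\Delta_m$ sends $y_{m\ell,r}$ to $\mathcal P_\ell\,y_{m,r}$.*
3. *The image of $y_{m,r}$ in $H^1(\mathbf Q_p,Q)$ is zero, where $Q=(\mathcal H_r/\mathcal H_r^+)\otimes(T_3/T_3^+)\psi(k)\langle m\rangle$.*

*Proof.* (1) The coefficient module is torsion-free, unramified outside $Npm$, and pure of weight $1-k\neq-2$. So its inertial $H^1$ has no Frobenius invariants at the other primes.

(2) The residual constituents of the coefficient module are all $T/\lambda$, so its $H^1$ is torsion-free. It thus suffices to check the relation after specializing at each character $\eta$ of $\Delta_m$.

Fix the components of $\Phi$ away from $\ell$, and let the level at $\ell$ vary. The construction then gives an $H(\mathbf Q_\ell)$-equivariant map from $\Pi_{\chi,\ell}$ to the Galois cohomology of the cuspidal part of $H^2$ of the tower. The target is a direct sum of irreducible tempered representations $\sigma$ of $H(\mathbf Q_\ell)$.

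Since $\Pi_{\chi,\ell}$ is irreducible, $\operatorname{Hom}_H(\Pi_{\chi,\ell},\sigma)$ has dimension at most one [Wa]. For unramified $\sigma$ it is spanned by the zeta integral. By (3.2) and (3.3), the image of $\Phi_\ell$ in $\sigma$ is the image of the spherical section multiplied by
$$\frac{L_\ell(2k-2,\mathrm{Sym}^2f_3\otimes\chi^2)}{L_\ell(\frac{k-1}2,\sigma\times\pi_3\times\chi)}.$$
The numerator restores the Euler factor omitted from the normalization of $x_{m\ell}$. This proves (2).

(3) Every simple subquotient of $\mathcal H_r[1/p]$ has $0$ among its Hodge–Tate weights. By Theorem 2.2(a) the map $H^2(\overline X_{K_m},\mathbb V)\to\mathcal H_r[1/p]$ is therefore zero. It follows that $y_{m,r}$ is rationally the extension obtained from the relative cohomology $H^3(\overline X_{K_m},\overline Z_r;\mathbb V)$, by pushout to $\mathcal H_r$ and pullback along $x_m$. Relative cohomology is de Rham [DN], so $y_{m,r}$ lies in $H^1_g$ at $p$.

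The constituents of $Q$ are potentially unramified twists of $1$ and $\epsilon^{-1}$. Hence $D_{\rm dR}(Q)=\mathrm{Fil}^0$ and $D_{\rm cris}(Q^*(1))^{\varphi=1}=0$. The residual constituents are those of $T/T^\sharp$, so $H^0(\mathbf Q_p,Q/\lambda)=0$. The Bloch–Kato dimension formula now gives $H^1_g(\mathbf Q_p,Q[1/p])=0$, and $H^1(\mathbf Q_p,Q)$ is torsion-free. ∎

**Theorem 5.3.** *For squarefree $m$ prime to $Np\ell_0$ there are classes $c_m\in H^1(\mathbf Q(m),T)$, unramified outside $Npm$, such that*
$$\operatorname{cores}_{\mathbf Q(m\ell)/\mathbf Q(m)}c_{m\ell}=\det\nolimits_{\mathcal O[\Delta_m]}\big(1-\mathrm{Fr}_\ell\mid T\langle m\rangle\big)\,c_m .$$
*Their images in $H^1(\mathbf Q_p,(T/T^\sharp)\langle m\rangle)$ vanish. The class $c_1$ is a $p$-adic limit point of the classes $\mathrm{tw}_r(y_{1,r})$.*

*Proof.* Choose an $\mathcal O$-linear retraction $\overline{\mathbf Z}_p\to\mathcal O$. One exists because, in a tower of finite extensions, each ring of integers is a direct summand of the next. Applying it and $\mathrm{tw}_r$ to $y_{m,r}$ gives classes
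$$c_{m,r}\in H^1(\mathbf Q,T\langle m\rangle/p^r).$$
The map $\mathrm{tw}_r$ turns $\mathcal P_\ell$ into the stated determinant. So by Proposition 5.2 these classes have the required properties modulo $p^r$.

For fixed $m$ and $n$, the classes with coefficients in $T\langle m\rangle/p^n$ which are unramified outside $Npm$ form a finite group. Define $c_m$ as the limit of the $c_{m,r}$ along one fixed non-principal ultrafilter in $r$. All the properties pass to the limit. ∎

**Remark 5.4.** Up to a unit, our Euler factor is congruent modulo $\ell-1$ to the one in Rubin's definition. The two conventions are interchangeable by [Ru, §9.6].

## 6. The reciprocity law

Let $C=\mathbf C_p$. In this section we omit the coefficient ring $\mathcal O$ from the notation. For $i=1,2$, the Hodge–Tate map to modular forms followed by $\Lambda_i$ gives $\nu_i:V_i\to C(1-k)$. The element $\omega_1$ gives $\nu_3:S\to C(k)$. Their product is a $G_{\mathbf Q_p}$-equivariant map
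$$\nu:V\longrightarrow C.$$
Choose a power $M$ of $N$ such that $K_1$ contains the principal congruence subgroup of level $M$. Put $F=\mathbf Q_p(\mu_M)$. By Tate, $H^1(F,C)=F\cdot\log\epsilon$, and the map induced by $\nu$ on $H^1$ is a component of the dual exponential.

**Theorem 6.1.** *There is a non-zero normalizing constant $u$ such that*
$$\nu(c_1)=u\Big(1-\frac{\alpha_1\alpha_2}{p\gamma}\Big)\Lambda(D\mathcal E^{\rm ord})\cdot\log\epsilon .$$
*Consequently $c_1$ has non-zero image in $H^1(\mathbf Q_p,V^\sharp/V^+)$.*

We compute at the cusp. Let $q_1,q_2,q_3$ be $e^{2\pi iz/M}$ for $z=z_{11},z_{22},z_{12}$, and put
$$A_3=\mathcal O_F[q_3^{\pm1}][[q_1,q_2]][1/q_1q_2]^\wedge_p,\qquad A_2=\mathcal O_F[[q_1,q_2]][1/q_1q_2]^\wedge_p .$$
Let $\mathcal U_d=\operatorname{Spa}(A_d[1/p],A_d)$. The Mumford and Tate uniformizations give maps $\mathcal U_3\to X_{K_1}$ and $\mathcal U_2\to Y_r^2$, with $L_i=\mu_{p^r}$. Let $\kappa_i$ be the Kummer class of $q_i$.

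The $q_i$ form a $p$-basis of $A_d/p$. Adjoining their $p$-power roots and $\mu_{p^\infty}$ therefore gives a perfectoid cover, with group $\mathbf Z_p(1)^d\rtimes\mathbf Z_p^\times$. We use the following standard consequences of almost purity and Tate's normalized traces; see [F1], [FC, VI.6], [Sc].

**(A)** $H^3(\mathcal U_3,\widehat{\mathcal O}^+(3))[1/p]=A_3[1/p]\,\kappa_1\kappa_2\kappa_3$, and this group injects into the geometric cohomology.

**(B)** The groups $H^i(\mathcal U_{d,C},\mathcal O^+/p^r(d))$ are almost zero for $i>d$. For $i=d$ they are almost the coinvariants of $\mathbf Z_p(1)^d$ on the perfectoid cover. Deleting the monomials with non-integral exponents gives an almost defined $G_F$-equivariant map $\varpi$ to $A_d\otimes\mathcal O_C/p^r$. It sends $g\kappa_1\cdots\kappa_d$ to $g$. In top degree corestriction is the natural map on coinvariants, so $\varpi$ turns the trace along $q_i\mapsto q_i^p$ into $U_p$.

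**(C)** The Hodge–Tate maps to modular forms, which give the top graded piece of the de Rham comparison, are defined locally. Up to non-zero constants, their $q$-expansions are computed as follows. Restrict to the cusp, use the toric part to project $\mathbb V$ to $\mathbf Z_p(3-k)$ or $\mathbb M$ to $\mathbf Z_p(-j)$, and apply $\varpi$.

**(D)** The kernel of $H^1(F,\mathcal O_C)\to F\log\epsilon$ has finite exponent, and its image is bounded.

*Proof of Theorem 6.1.* We scale the maps $\nu_i$ to be integral. We write $\approx$ for equality after multiplication by a power of $p$ which is independent of $r$.

Restrict $x_1$ to $\mathcal U_3$, project $\mathbb V$ to $\mathbf Z_p(3-k)$, and apply $\nu_3$. By (A), (C) and Lemma 4.1, the resulting class satisfies
$$\bar x\approx u_0\,\mathcal E_1(q_1,q_2,q_3)\,\kappa_1\kappa_2\kappa_3\quad\text{in }H^3(\mathcal U_3,\widehat{\mathcal O}^+(3)),\tag{6.1}$$
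with $u_0\neq0$. Write $\mathcal E_1=\sum a(n_1,n_2,n_3)q_1^{n_1}q_2^{n_2}q_3^{n_3}$.

The preimage of $\mathcal U_2$ in $Z_r$ is its base change to $F_r=F(\mu_{p^r})$. There $\iota_r$ is given by $q_3=\zeta$, a primitive $p^r$-th root of unity. The section $\theta$ generates $L_1\otimes L_2(-1)=\mu_{p^r}$. By (5.1), $w_r$ modulo $p^r$ generates the toric line $\mu_{p^r}\subset\mathbb L/p^r$. So each is a unit multiple of $\zeta$.

Pairing with $w_r^{k-3}$ and multiplying by $\theta^{-j}$ thus amounts, up to a unit $u_r'$, to tensoring with $\zeta^{\otimes(k-3-j)}=\zeta^{\otimes-1}$. The class $\kappa_3$ restricts to the Kummer class of $\zeta$. After this twist it is the homomorphism
$$g\longmapsto\frac{\epsilon(g)-1}{p^r}\equiv p^{-r}\log\epsilon(g)\pmod{p^r},\qquad g\in G_{F_r}.$$
By (D), we have in $H^1(F,\mathcal O_C)$
$$\operatorname{cores}_{F_r/F}\big(\zeta^n\,p^{-r}\log\epsilon\big)\approx\rho_r(n)\log\epsilon,\qquad \rho_r(n)=p^{-r}\operatorname{Tr}(\zeta^n)=1_{p^r\mid n}-p^{-1}1_{p^{r-1}\mid n}.$$
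By (6.1) and the projection formula, the trace to $Y_r^2$ of the twisted class therefore restricts on $\mathcal U_2$ to
$$\approx u_0u_r'\,g_r\,\kappa_1\kappa_2\cup\log\epsilon,\qquad g_r=\sum a(n_1,n_2,n_3)\rho_r(n_3)q_1^{n_1}q_2^{n_2}.$$

Now pass to $H^1(F,H^2)$ and apply $\varpi$. By (B) this commutes with the ordinary projector in each variable. On the fixed space $e_{\rm ord}M_k(\Gamma_0(Np))$, the functional $\Lambda_i$ is a finite linear combination of Fourier coefficients. Hence (C) and (5.2) give
$$\nu(\mathrm{tw}_r\,y_{1,r})\approx u_1u_r'\,\Lambda(e_{\rm ord}g_r)\log\epsilon\quad\text{in }H^1(F,\mathcal O_C/p^r),\tag{6.2}$$
where $u_1\neq0$ is independent of $r$.

From the $q$-expansions,
$$(U_p\otimes U_p)^rg_r=D(U^r\mathcal E_1)-p^{-1}(U_p\otimes U_p)D(U^{r-1}\mathcal E_1).$$
Also $\gamma^{-r}U^r\mathcal E_1$ tends to $\mathcal E^{\rm ord}$, and $\Lambda\circ(U_p\otimes U_p)=\alpha_1\alpha_2\Lambda$. It follows that
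$$\Big(\frac{\alpha_1\alpha_2}{\gamma}\Big)^r\Lambda(e_{\rm ord}g_r)\longrightarrow\Big(1-\frac{\alpha_1\alpha_2}{p\gamma}\Big)\Lambda(D\mathcal E^{\rm ord}).$$
The units $u_r'(\gamma/\alpha_1\alpha_2)^r$ converge to a unit along the ultrafilter. By (D) we may pass to the limit in (6.2), which gives the formula.

The factor in parentheses is non-zero because $\alpha_1,\alpha_2,\gamma$ are units. The period is non-zero by Proposition 3.2. Finally, $c_1$ comes from $V^\sharp$ at $p$, and $\nu$ kills $V^+$, whose Hodge–Tate weights are positive. ∎

## 7. Selmer groups

**Theorem 7.1.** *Suppose that Assumption 2.1 holds and that $\psi$ takes a value $\zeta\in\mathbf Z_p^\times\setminus\{\pm1\}$. Then*
$$H^1_f\big(\mathbf Q,V_1\otimes V_2\otimes V_3\otimes\psi^{-1}(k)\big)=H^1_f\big(\mathbf Q,V_1\otimes V_2\otimes V_3\otimes\psi(2k-2)\big)=0.$$
*Equivalently, the corresponding Bloch–Kato Selmer groups with divisible coefficients are finite.*

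We give the form of Kolyvagin's argument that is needed for a tame system; compare [Ru, §9.1]. Fix a cocycle $c$ representing $c_1$.

**Lemma 7.2.** *Let $\ell\nmid Np\ell_0$ be a prime with arithmetic Frobenius $\phi$. Put $d=\det(1-\phi^{-1}\mid T)$, which is non-zero by purity. Suppose that*
$$p^n\mid d,\qquad p^n\mid\#\Delta_\ell,\qquad \#\Delta_\ell\,(\phi-1)^{-1}\in p^n\operatorname{End}(T).$$
*Then there is a cocycle $\kappa$ with values in $T/p^n$, unramified outside $Np\ell$, whose image in $H^1(\mathbf Q_p,(T/T^\sharp)/p^n)$ is zero. For a generator $t$ of tame inertia at $\ell$ it satisfies*
$$\kappa(t)\equiv d\,(\phi-1)^{-1}c(\phi)\pmod{p^n}.$$

*Proof.* Let $t$ act on $\mathcal O[\Delta_\ell]$ by the generator $\sigma$, and choose $\phi$ to act trivially there. Represent $c_\ell$ by a cocycle $\mathbf c$ with values in $T\langle\ell\rangle$ whose augmentation is exactly $dc$. Modulo $(p^n,(\sigma-1)^2)$ we have $\mathbf c=(\sigma-1)\kappa$ for a cocycle $\kappa$. The condition at $p$ follows from Theorem 5.3, since $H^0(\mathbf Q_p,(T/T^\sharp)/p^n)=0$.

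Since $c(t)=0$, we can write $\mathbf c(t)=(\sigma-1)z$. Evaluate $\mathbf c$ on the relation $\phi t=t^\ell\phi$. As $\sigma^\ell=\sigma$, we get
$$(\sigma-1)\big((\phi-1)z-\mathbf c(\phi)\big)=0.$$
So the inner expression is a multiple of the norm element. The augmentation $z_0$ of $z$ therefore satisfies $(\phi-1)z_0\in d\,c(\phi)+\#\Delta_\ell\,T$. The formula follows because $\kappa(t)\equiv z_0$. ∎

*Proof of Theorem 7.1.* Suppose that $s\in H^1_f(\mathbf Q,V^*(1))$ is non-zero. At every $v\neq p$ the Frobenius weights of $V^*(1)$ are at least $k-6>0$. Hence $s$ is locally trivial away from $p$.

At $p$ the class $s$ comes from $(V/V^+)^*(1)$, since the quotient $(V^+)^*(1)$ has trivial $H^1_f$. Global duality gives $\langle c,s\rangle_p=0$. This pairing factors through the one-dimensional space $H^1(\mathbf Q_p,V^\sharp/V^+)$, in which $c$ is non-zero by Theorem 6.1. So $s$ comes from $(V/V^\sharp)^*(1)$ at $p$. After scaling, $s$ is represented by a cocycle with values in $T^*(1)$ which has these local properties integrally.

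By Assumption 2.1(2) there is $\tau\in G_{\mathbf Q(\mu_{p^\infty})}$ with $\psi(\tau)=\zeta$ which acts on $T_i$ by $\operatorname{diag}(b_i,b_i^{-1})$, where
$$b_1=b_2=1+p,\qquad b_3=\zeta^{-1}(1+p)^{-2}.$$
Since $\zeta^2\neq1$, the eigenvalue $1$ of $\tau$ on $V$ is simple. The adjugate $\operatorname{adj}(\tau-1)$ is thus a non-zero multiple of the projector onto the fixed line.

Let $\mathcal K$ be the field cut out by the $T_i$, $\psi$ and $\epsilon$. The central element $(-1,1,1)$ of its Galois group acts on $V$ and $V^*(1)$ by $-1$. Hence $c$ and $s$ restrict to non-zero homomorphisms on $G_{\mathcal K}$. By irreducibility their images span $V$ and $V^*(1)$.

A group is not the union of two proper subgroups. So there is $g\in G_{\mathcal K}$ for which both $c(g)$ and $s(g)$ have non-zero components on the $\tau$-fixed lines. Replacing $\tau$ by $g^a\tau$ for a suitable integer $a$, we obtain
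$$\beta=\langle\operatorname{adj}(\tau-1)c(\tau),s(\tau)\rangle\neq0.$$

Choose $n$ with $p^n\nmid\beta$. Let $h\in G_{\mathbf Q^{\rm ab}}$ act by $\operatorname{diag}(1+p,(1+p)^{-1})$ on $T_1$ and trivially on $T_2$ and $T_3$. The elements $\tau'=\tau h^{a!}$ tend to $\tau$ as $a\to\infty$. For large $a$ the determinant of $\tau'-1$ is non-zero and divisible by $p^n$. Fix such an $a$, large enough that $\tau'$ and $\tau$ have the same action on $T/p^n$ and the same values of $c$ and $s$ modulo $p^n$.

By Chebotarev choose $\ell$ whose Frobenius $\phi$ is sufficiently close to $\tau'$. Since $\epsilon(\tau')=1$, we can make $\#\Delta_\ell$ as large as we wish while $(\phi-1)^{-1}$ stays bounded. So Lemma 7.2 applies.

Consider the local pairings of $\kappa$ with $s$ modulo $p^n$. They vanish outside $Np\ell$, where both classes are unramified. They vanish at primes dividing $N$, where $s$ is trivial. They vanish at $p$ by the two local conditions. At $\ell$ we have $d(\phi-1)^{-1}=\det(\phi)^{-1}\operatorname{adj}(\phi-1)$, so the pairing is a unit multiple of $\beta$ modulo $p^n$. This is non-zero, which contradicts global duality.

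Hence $H^1_f(\mathbf Q,V^*(1))=0$. Both $D_{\rm dR}(V)/\mathrm{Fil}^0$ and $H^0(\mathbf R,V)$ have dimension $4$. The Greenberg–Wiles formula therefore gives $H^1_f(\mathbf Q,V)=0$ as well. ∎

**Remark 7.3.** The condition on $\zeta$ is used only to find $\tau$, so Theorems 5.3 and 6.1 hold without it. If $\psi^2=1$, then $G_{\mathbf Q(\mu_{p^\infty})}$ preserves a symplectic form on $V$ and no such $\tau$ exists. We do not prove (1.1) in that case.
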